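# Orlov's dimension conjecture for flag varieties and globally F-regular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured that the Rouquier dimension of the derived category of a smooth variety equals the dimension of the variety. We prove this for every flag variety $G/P$, in all types and over every field. We also prove the equality for all Schubert varieties over algebraically closed fields, and for all projective or affine globally F-regular varieties. As a by-product, we show that diagonal dimension is not upper semicontinuous in families.

## 1. Introduction

### The problem

Write $D^b(X)$ for the bounded derived category of coherent sheaves on a variety $X$. For a class of objects $\mathcal S$, consider iterated extensions with $n+1$ layers, each layer a finite direct sum of shifts of objects of $\mathcal S$. Let $\langle\mathcal S\rangle_n$ be the class of direct summands of such extensions. The *Rouquier dimension* $\operatorname{Rdim}X$ is the least $n$ such that $D^b(X)=\langle E\rangle_n$ for a single object $E$.

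For $X$ smooth and projective, call $E\boxtimes E'\in D^b(X\times X)$ a *rank-one kernel*, and put $\mathcal R_n=\langle\text{rank-one kernels}\rangle_n$. The *diagonal dimension* $\operatorname{Ddim}X$ is the least $n$ with $\mathcal O_\Delta\in\mathcal R_n$. It is known [Ro, §7], [BF], [EL] that
$$\dim X\le \operatorname{Rdim}X\le \operatorname{Ddim}X\le 2\dim X. \tag{1}$$
The first inequality holds for every variety over a field [Ro, Prop. 7.17].

**Conjecture** (Orlov [Or]). If $X$ is smooth and quasi-projective, then $\operatorname{Rdim}X=\dim X$.

### Previous results

The main known cases are:

- smooth affine varieties, quadrics and flag varieties of type A (Rouquier [Ro], using the resolutions of Beilinson and Kapranov);
- curves (Orlov [Or]);
- del Pezzo surfaces, the threefolds $V_5$ and $V_{22}$, and certain blow-ups of projective spaces (Ballard–Favero [BF], Pirozhkov [Pi]);
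- certain varieties of dimension at most three with a known mirror (Bai–Côté [BC], who also give a fuller list of cases);
- toric varieties (Favero–Huang [FH], Hanlon–Hicks–Lazarev [HHL]).

Rouquier raised the case of flag varieties outside type A in [Ro, §7]. Samokhin and van der Kallen [SK] have since constructed full exceptional collections on all $G/P$, but their lengths usually far exceed $\dim G/P+1$. In characteristic $p$, high Frobenius pushforwards are known to give generators [BILMP]. To my knowledge, the conjecture was open both for general $G/P$ and for globally F-regular varieties.

### New results

Parabolic subgroups are smooth throughout.

**Theorem A.** Let $G$ be a split semisimple group and $P$ a parabolic subgroup.

1. Over an algebraically closed field of any characteristic, every Schubert variety $X\subset G/P$ has $\operatorname{Rdim}X=\dim X$. If $X$ is smooth, then also $\operatorname{Ddim}X=\dim X$.
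2. Over any field, $\operatorname{Rdim}X=\operatorname{Ddim}X=\dim X$ for every projective variety $X$ that becomes isomorphic to $G/P$ over a finite separable extension.

A normal variety in characteristic $p$ is *globally F-regular* if, for each effective divisor $H$, the map $\mathcal O_X\to F^e_*\mathcal O_X(H)$ splits for some $e\geq1$. For affine varieties this is strong F-regularity.

**Theorem B.** Let $X$ be a projective or affine globally F-regular variety over an algebraically closed field of characteristic $p>0$. Then $\operatorname{Rdim}X=\dim X$. If $X$ is smooth and projective, then also $\operatorname{Ddim}X=\dim X$.

The reductions of a complex log Fano variety modulo all sufficiently large primes are globally F-regular [SS]. So every smooth complex Fano variety satisfies Orlov's conjecture after reduction modulo almost every prime.

Now let $U$ be a smooth variety over an algebraically closed field $k$ of characteristic zero. On the bar complex of the abstract group $GL_r(\mathcal O(U))$, with coefficients in $k$, define
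$$\theta[g_1|\cdots|g_n]=\operatorname{tr}\big((g_1\cdots g_n)^{-1}\,dg_1\wedge\cdots\wedge dg_n\big)\in\Omega^n(U).$$
Let $\mathcal L^n(U)$ be the span of the forms $\theta(c)$, over all $r$ and all $n$-cycles $c$.

**Theorem C.** Let $X$ be a smooth projective variety of dimension $d$ over $k$, and let $D$ be an effective anticanonical divisor. If $\mathcal L^d(X\setminus D)\ne0$, then $\operatorname{Rdim}X=\operatorname{Ddim}X=d$.

Elagin and Lunts [EL] expected diagonal dimension to be upper semicontinuous in families. That would transfer Theorem B to characteristic zero. It is false.

**Theorem D.**

1. A smooth projective hypersurface $Y$ of dimension $n\ge1$ over an algebraically closed field of characteristic $p>0$ has $\operatorname{Rdim}Y\le\operatorname{Ddim}Y\le n+2$.
2. For transcendental $\psi\in\mathbb C$, the quintic threefold $\sum x_i^5=5\psi x_0\cdots x_4$ has diagonal dimension $6$.
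3. Diagonal dimension is not upper semicontinuous in smooth projective families. Moreover, some smooth complex Fano fivefold has diagonal dimension at least $6$.

We do not prove Orlov's conjecture for arbitrary varieties, nor for arbitrary Fano varieties in characteristic zero.

### The method and its sources

A related decomposition of the diagonal appears in Dawydiak's paper [Da] on Lusztig's ring $J_0=K_G(G/B\times G/B)$. The unit of $J_0$ is a sum of rank-one classes. Dawydiak's idea is to lift such K-theoretic data to coherent rank-one kernels and to compute with them under convolution. His lifts use explicit dual bases, which he constructs for $SL_2$ and $SL_3$.

We ask only that the unit $\mathcal O_\Delta$ be a *summand* of a short complex of rank-one kernels, and this needs no dual bases. In characteristic zero we build the complex by lifting a class in the homology of $GL_r(\mathcal O(U))$ to coherent kernels. In characteristic $p$ we use the stability of rank-one kernels under Frobenius pushforward. We do not need the singular support theory of [Da]. Theorem A shows that Lusztig's number $a(\mathbf c_0)=\dim G/B$, which appears in [Da] as a cohomological amplitude, is exactly the number of cones needed to build the non-equivariant unit from rank-one kernels.

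The use of Frobenius is suggested by the toric case (Bondal; see [BDM]). The map $\theta$ is the Dennis trace. The complex of lattices in §4 imitates the Bruhat–Tits building. The two-form in §5 is of the kind used by Mellit [Me].

## 2. Reductions

An exact functor $\Phi$ sends $\langle\mathcal S\rangle_n$ into $\langle\Phi\mathcal S\rangle_n$. Enlarging $\mathcal S$ by direct summands does not change $\langle\mathcal S\rangle_n$.

Call $\Phi:D^b(Z)\to D^b(X)$ *dense* if every object of $D^b(X)$ is a summand of an object in its image. In that case $\operatorname{Rdim}X\le\operatorname{Rdim}Z$. The next two lemmas are standard.

**Lemma 1.** Let $\pi:Z\to X$ be a morphism of projective varieties with $R\pi_*\mathcal O_Z=\mathcal O_X$. Then $\operatorname{Rdim}X\le\operatorname{Rdim}Z$. If both are smooth, then $\operatorname{Ddim}X\le\operatorname{Ddim}Z$.

*Proof.* For $K\in D^b(X)$, the projection formula gives a triangle
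$$R\pi_*\tau^{<-m}L\pi^*K\to K\to R\pi_*\tau^{\ge -m}L\pi^*K.$$
For $m\gg0$ the first arrow vanishes for degree reasons. So $R\pi_*$ is dense. For the second claim, $R(\pi\times\pi)_*$ preserves rank-one kernels and sends $\mathcal O_{\Delta_Z}$ to $\mathcal O_{\Delta_X}$. ∎

**Lemma 2.** Let $X$ be smooth, projective and geometrically integral over $k$. For any field extension $k'/k$ we have $\operatorname{Ddim}X_{k'}\le\operatorname{Ddim}X$. Equality holds if $k'/k$ is separable algebraic.

*Proof.* The inequality follows by base change.

For the converse we may assume that $k'/k$ is finite, because membership in $\mathcal R_n$ involves finitely many objects and morphisms. Let $\pi:X_{k'}\to X$ be the projection. By separability, $X_{k'}\times_{k'}X_{k'}$ is open and closed in $X_{k'}\times_kX_{k'}$. So the pushforward of $E\boxtimes_{k'}E'$ to $X\times_kX$ is a summand of $\pi_*E\boxtimes_k\pi_*E'$. The diagonal pushes forward to $\mathcal O_\Delta^{\oplus[k':k]}$. ∎

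## 3. Proof of Theorem B

Let $d=\dim X$. Put $S=\mathbb P^d$ if $X$ is projective, and $S=\mathbb A^d$ if $X$ is affine. In both cases $\operatorname{Rdim}S=d$ by [Ro].

A general linear projection gives a finite, surjective, generically étale morphism $f:X\to S$. Globally F-regular varieties are Cohen–Macaulay [Sm], so $f$ is flat.

**Step 1: splitting off the diagonal up to a divisor.** Put $X_2=X\times_SX\subset X\times X$. Let $I\subset\mathcal O_{X_2}$ be the ideal of the diagonal, and let $J$ be its annihilator. Then $J$ is a coherent module over $\mathcal O_{X_2}/I=\mathcal O_\Delta$.

Over the étale locus of $f$, the diagonal is open in $X_2$. Hence the composite $J\to\mathcal O_{X_2}\to\mathcal O_\Delta$ is an isomorphism at the generic point of $\Delta$. Some twist of $J$ by a line bundle is globally generated, so it has a section that is nonzero at that point. We obtain an effective Cartier divisor $H$ on $X$ and maps
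$$\mathcal O_\Delta\to\mathcal O_{X_2}\otimes \mathrm{pr}_1^*\mathcal O(H)\to\Delta_*\mathcal O(H) \tag{2}$$
whose composite is the canonical inclusion.

Choose $e$ and a retraction $\rho$ of $\mathcal O_X\to F^e_*\mathcal O_X(H)$.

**Step 2: Rouquier dimension.** For a coherent sheaf $M$, apply the underived functor $\mathrm{pr}_{1*}(-\otimes\mathrm{pr}_2^*M)$ to (2). This factors the canonical map $M\to M(H)$, naturally in $M$, as
$$M\to(f^*f_*M)(H)\to M(H).$$

Let $K$ be a bounded complex of coherent sheaves, and let $M=F^{e*}K$ be its termwise, underived pullback. The projection formula for the affine morphism $F^e$ gives maps of complexes
$$K\to F^e_*M\to F^e_*\big((f^*f_*M)(H)\big)\to F^e_*(M(H))=K\otimes F^e_*\mathcal O(H)\xrightarrow{1\otimes\rho}K.$$
Their composite is the identity.

Since $f$ is flat and $F^e$ is finite, the formula $\Psi(N)=F^e_*((f^*N)(H))$ defines an exact functor $D^b(S)\to D^b(X)$, computed termwise. We have shown that $K$ is a summand of $\Psi(f_*M)$. So $\Psi$ is dense and $\operatorname{Rdim}X\le d$.

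**Step 3: diagonal dimension.** Let $X$ be smooth and projective. Push (2) forward by the $e$-th absolute Frobenius of $X\times X$. Using $\rho$ again, we see that $\mathcal O_\Delta$ is a summand of
$$F^e_*\big(\mathcal O_{X_2}\otimes\mathrm{pr}_1^*\mathcal O(H)\big). \tag{3}$$

The flat morphism $f\times f$ pulls Beilinson's resolution of the diagonal of $\mathbb P^d$ back to a resolution of $\mathcal O_{X_2}$. As the ground field is perfect, $F^e_*(E\boxtimes E')\cong F^e_*E\boxtimes F^e_*E'$. Therefore (3) has a resolution with terms
$$F^e_*\big(f^*\mathcal O(-i)\otimes\mathcal O(H)\big)\boxtimes F^e_*f^*\big(\Omega^i_{\mathbb P^d}(i)\big),\qquad 0\le i\le d.$$
So $\mathcal O_\Delta\in\mathcal R_d$. The lower bounds come from (1). ∎

## 4. Proof of Theorem C

Put $U=X\setminus D$ and $R=\mathcal O(U)$. We may assume $d\ge1$.

We use the following standard description of $\theta$ [Lo, §§1.2, 1.3, 8.4]. The Dennis trace
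$$[g_1|\cdots|g_n]\mapsto\sum_{i_0,\dots,i_n}\big((g_1\cdots g_n)^{-1}\big)_{i_ni_0}\otimes(g_1)_{i_0i_1}\otimes\cdots\otimes(g_n)_{i_{n-1}i_n} \tag{4}$$
is a chain map to the Hochschild complex of $R$. The map $a_0\otimes\cdots\otimes a_n\mapsto a_0\,da_1\wedge\cdots\wedge da_n$ kills Hochschild boundaries. The composite of the two is $\theta$. In particular, $\theta$ kills boundaries.

Fix $\Gamma=GL_r(R)$ and a class $c\in H_d(\Gamma,k)$ with $\theta(c)\neq0$.

### Step 1: representing $c$ with poles bounded by $D$

Let $j:U\to X$ be the inclusion. A *lattice* is a coherent subsheaf $E\subset j_*\mathcal O_U^r$ with $E|_U=\mathcal O_U^r$. The group $\Gamma$ acts on lattices. Put $O_m=\mathcal O_X(mD)^r$. Every lattice lies between $O_{-m}$ and $O_m$ for $m\gg0$.

Let $\mathcal T$ be the simplicial set whose $n$-simplices are the chains of lattices
$$E_0\supseteq E_1\supseteq\cdots\supseteq E_n\supseteq E_0(-D).$$
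Faces delete an $E_i$, and degeneracies repeat one.

**Lemma 3.** $\mathcal T$ has the homology of a point.

*Proof.* The rule $\phi_m(E)=E+O_m$ defines a simplicial self-map of $\mathcal T$. For a simplex as above,
$$(\phi_{m+1}E_0)(-D)=E_0(-D)+O_m\subseteq\phi_mE_n.$$
Hence each sequence $(\phi_{m+1}E_0,\dots,\phi_{m+1}E_i,\phi_mE_i,\dots,\phi_mE_n)$ is a simplex. The alternating sum of these over $i$ is a chain homotopy between $\phi_{m+1}$ and $\phi_m$.

A given cycle is fixed by $\phi_m$ for $m\ll0$. For $m\gg0$, the map $\phi_m$ sends it into the simplicial point $\{O_m\}$. So every reduced cycle is a boundary. ∎

Let $E\Gamma$ be the contractible simplicial set with $n$-simplices $(\gamma_0,\dots,\gamma_n)\in\Gamma^{n+1}$. Put $\Sigma=\Gamma\backslash(\mathcal T\times E\Gamma)$. By Lemma 3, the chain complex of $\mathcal T\times E\Gamma$ is a free $k\Gamma$-resolution of $k$. So projection induces an isomorphism $H_*(\Sigma,k)\cong H_*(\Gamma,k)$.

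Set $A_i=\gamma_i^{-1}E_i$ and $g_i=\gamma_{i-1}^{-1}\gamma_i$. This identifies an $n$-simplex of $\Sigma$ with a diagram of lattices
$$\sigma=\big(A_0\xleftarrow{g_1}A_1\xleftarrow{g_2}\cdots\xleftarrow{g_n}A_n\big),\qquad g_i\in\Gamma,$$
such that $g_\sigma=g_1\cdots g_n$ satisfies
$$g_\sigma^{-1}A_0\subseteq A_n(D). \tag{5}$$
The faces $\partial_i\sigma$ are those of the nerve of a category. The projection sends $\sigma$ to $[g_1|\cdots|g_n]$.

Represent $c$ by a $d$-cycle $\sum a_\sigma\sigma$ of $\Sigma$. Let $\Sigma'$ be the finite set consisting of its simplices and all their iterated faces.

### Step 2: a complex of rank-one kernels

Fix a bounded resolution $\mathcal O_X\to\mathcal I$ by injective quasi-coherent sheaves. Put $A^\vee=\mathcal Hom(A,\mathcal I)$, a functorial model of the derived dual. For $0\le n\le d$, set
$$C_n=\bigoplus_{\sigma\in\Sigma'_n}A_0^\vee\boxtimes A_n.$$
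The $i$-th face map sends the summand indexed by $\sigma$ to the one indexed by $\partial_i\sigma$. It is $g_1^\vee\boxtimes1$ for $i=0$, the identity for $0<i<n$, and $1\boxtimes g_n$ for $i=n$.

These maps satisfy the simplicial identities, so their alternating sums define a double complex. Let $C$ be its total complex, with $C_n$ in column $-n$. There are $d+1$ columns, so $C\in\mathcal R_d$.

The evaluation maps $A_0^\vee\boxtimes A_0\to\Delta_*\mathcal I$ coequalize the two face maps $C_1\to C_0$. They define a morphism $\varepsilon:C\to\mathcal O_\Delta$ in $D^b(X\times X)$. We will construct a section of $\varepsilon$.

### Step 3: a morphism $\mathcal O_\Delta\to C$

The normal bundle of the diagonal has determinant $\omega_X^{-1}\cong\mathcal O(D)$. Grothendieck duality therefore gives
$$\operatorname{Hom}(\mathcal O_\Delta,K)\cong\mathbb H^{-d}\big(X,(L\Delta^*K)(D)\big), \tag{6}$$
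naturally in $K\in D^b(X\times X)$.

Since $X$ is smooth, $L\Delta^*(A_0^\vee\boxtimes A_n)=R\mathcal Hom(A_0,A_n)$. Filtering $C$ by columns gives a spectral sequence
$$E_1^{-n,q}=\bigoplus_{\sigma\in\Sigma'_n}\operatorname{Ext}^q(A_0,A_n(D))\ \Longrightarrow\ \mathbb H^{q-n}\big(X,(L\Delta^*C)(D)\big).$$
It is supported in the range $0\le n\le d$, $q\ge0$. Hence $\mathbb H^{-d}$ is the kernel of $\delta:E_1^{-d,0}\to E_1^{-d+1,0}$. For $h\in\operatorname{Hom}(A_0,A_d(D))$ in the summand $\sigma$, this differential is
$$\delta(h\cdot\sigma)=hg_1\cdot\partial_0\sigma+\sum_{0<i<d}(-1)^ih\cdot\partial_i\sigma+(-1)^dg_dh\cdot\partial_d\sigma.$$

By (5), the expression $z=\sum a_\sigma\, g_\sigma^{-1}\cdot\sigma$ is an element of $E_1^{-d,0}$. Moreover,
$$\delta(g_\sigma^{-1}\cdot\sigma)=\sum_i(-1)^i g_{\partial_i\sigma}^{-1}\cdot\partial_i\sigma.$$
Since $\sum a_\sigma\sigma$ is a cycle, $\delta z=0$. By (6), $z$ defines a morphism $s:\mathcal O_\Delta\to C$.

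### Step 4: the composite $\varepsilon s$ is nonzero

Let $V=\operatorname{Spec}Q$ be a nonempty affine open subset of $U$. Under (6), $\varepsilon s$ corresponds to $\varepsilon_*z$. It suffices to show that the restriction of this class to
$$\mathbb H^{-d}(V,L\Delta^*\mathcal O_\Delta)=\operatorname{Tor}_d^{Q\otimes Q}(Q,Q)=HH_d(Q)$$
is nonzero.

On $V$ every lattice equals $\mathcal O^r$, so we may replace $\mathcal I$ by $\mathcal O$. Then $C|_{V\times V}$ is a complex of free $Q$-bimodules. Each summand is spanned by tensors $\lambda\otimes v$ of a row vector and a column vector. On the summand $\sigma\in\Sigma'_n$, define
$$\lambda\otimes v\mapsto\sum_{i_0,\dots,i_n}\lambda_{i_0}\otimes(g_1)_{i_0i_1}\otimes\cdots\otimes(g_n)_{i_{n-1}i_n}\otimes v_{i_n}\in Q^{\otimes(n+2)}.$$
This commutes with all face maps and lifts $\varepsilon$ to the bar resolution of $Q$.

After restriction to the diagonal, $\lambda\otimes v$ becomes the matrix $v\lambda$. So $z$ maps to the Dennis trace (4) of a cycle representing $c$. The associated differential form is $\theta(c)|_V\ne0$.

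Thus $\varepsilon s$ is a nonzero element of $\operatorname{End}(\mathcal O_\Delta)=k$. Hence $\mathcal O_\Delta$ is a summand of $C\in\mathcal R_d$, and (1) finishes the proof. ∎

## 5. Proof of Theorem A

Until the last two paragraphs of this section, $k$ is algebraically closed of characteristic zero.

**Lemma 4.** For a smooth variety $U$, the space $\mathcal L^*(U)$ is closed under wedge products and contains $d\log a$ for every unit $a$.

*Proof.* The chain $[a]$ is a cycle, and $\theta[a]=d\log a$.

Let $c$ be an $m$-cycle for $GL_r$ and $c'$ an $n$-cycle for $GL_{r'}$. The maps $g\mapsto g\otimes1$ and $h\mapsto1\otimes h$ have commuting images in $GL_{rr'}$. So the shuffle product $c\times c'$ is a cycle there. The matrix-valued one-forms $dg\otimes1$ and $1\otimes dh$ anticommute, which cancels the sign of each shuffle. Therefore
$$\theta(c\times c')=\binom{m+n}{m}\,\theta(c)\wedge\theta(c').\qquad∎$$

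We may take $G$ simply connected. Let $B=TN$ and $B^-=TN^-$ be opposite Borel subgroups, with Weyl group $W$. Choose a faithful representation $G\subset GL_r$ in which $T$ is diagonal, $N$ is upper triangular and $N^-$ is lower triangular. Its trace form $\langle\,,\rangle$ is nondegenerate on $\mathfrak g$. We have $\mathfrak b^\perp=\mathfrak n$, and both $\mathfrak n$ and $\mathfrak n^-$ are isotropic.

Fix $w\in W$ of length $d$, with a representative $\dot w\in G(k)$. Put
$$U=(BwB\cap B^-B)/B,\qquad R=\mathcal O(U).$$
This is an open subset of the Schubert cell. It is nonempty because the closure of the cell contains the point $B/B$.

Each $x\in U$ has a unique representative $u\dot w$ with $u\in N\cap\dot wN^-\dot w^{-1}$. It factors uniquely as
$$u\dot w=vb,\qquad b=tu',\qquad v\in N^-,\ t\in T,\ u'\in N. \tag{7}$$
All these factors are regular functions of $x$, so they are elements of $G(R)\subset\Gamma=GL_r(R)$.

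Note that $\theta[g|h]=\operatorname{tr}(g^{-1}dg\wedge dh\,h^{-1})$. Define the two-form
$$\eta=\theta[v|b].$$

**Lemma 5.** $\eta\in\mathcal L^2(U)$.

*Proof.* Let $\Gamma_0$ be the kernel of $\Gamma\to H_1(\Gamma,k)$. For $g\in\Gamma_0$, choose a 2-chain $c_g$ with boundary $[g]$, and put
$$q(g)=\theta(c_g)\in\Omega^2(U)/\mathcal L^2(U).$$
This does not depend on the choice of $c_g$. Since $\partial[g|h]=[g]+[h]-[gh]$, for $g,h\in\Gamma_0$ we have
$$q(g)+q(h)-q(gh)\equiv\theta[g|h]\pmod{\mathcal L^2(U)}. \tag{8}$$

Suppose a subgroup $\Pi\subset\Gamma$ satisfies $\theta[g|h]\in\mathcal L^2(U)$ for all $g,h\in\Pi$. If $g\in\Pi$ has zero class in $H_1(\Pi,k)$, then $g\in\Gamma_0$ and $q(g)=0$. We apply this to three kinds of subgroup.

- **$\Pi=G(k)$.** Here $\theta[g|h]=0$ and $\Pi$ is perfect. So $q(\dot w)=0$.
- **$\Pi=B(R)$ or $B^-(R)$.** Here $\theta[g|h]=\sum_i d\log g_{ii}\wedge d\log h_{ii}$, which lies in $\mathcal L^2(U)$ by Lemma 4. A root element $x_\alpha(a)$ equals the commutator $[\tau,x_\alpha(a)]$ for any $\tau\in T(k)$ with $\alpha(\tau)=2$. Root elements generate $N(R)$ and $N^-(R)$. So $q(u)=q(u')=q(v)=0$.
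- **$\Pi=T(R)\cdot N_G(T)(k)$.** Here $g^{-1}dg$ and $dh\,h^{-1}$ are diagonal, with logarithmic derivatives of units as entries. So again $\theta[g|h]\in\mathcal L^2(U)$. Since $G$ is semisimple, $\prod_{y\in W}y(t)=1$. Hence $|W|\,[t]=0$ in $H_1(\Pi,k)$, and $q(t)=0$.

We have $\theta[u|\dot w]=\theta[t|u']=0$. So (8) gives $q(u\dot w)=q(b)=0$. By (7) and (8),
$$\eta\equiv q(v)+q(b)-q(u\dot w)=0.\qquad∎$$

**Lemma 6.** Let $x\in U$ and $\xi\in T_xU$. If $dt(\xi)=0$ and $\eta(\xi,-)=0$, then $\xi=0$.

*Proof.* Let $\mathfrak b_x=\operatorname{Ad}_v\mathfrak b$ be the stabilizer of $x$ in $\mathfrak g$. Put
$$\alpha=(du\,u^{-1})(\xi)\in\mathfrak n,\qquad \zeta=(dv\,v^{-1})(\xi)\in\mathfrak n^-,\qquad \beta=\operatorname{Ad}_v\big((db\,b^{-1})(\xi)\big)\in\mathfrak b_x.$$
Differentiating (7) gives $\alpha=\zeta+\beta$. Define $\alpha',\zeta',\beta'$ in the same way for an arbitrary $\xi'\in T_xU$. By invariance of the trace form,
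$$\eta(\xi,\xi')=\langle\zeta,\beta'\rangle-\langle\zeta',\beta\rangle.$$

The condition $dt(\xi)=0$ says that $\beta\in\operatorname{Ad}_v\mathfrak n=\mathfrak b_x^\perp$. Since $\mathfrak n$ and $\mathfrak n^-$ are isotropic,
$$0=\langle\alpha,\alpha'\rangle=\langle\zeta,\beta'\rangle+\langle\beta,\zeta'\rangle.$$
It follows that
$$0=\eta(\xi,\xi')=-2\langle\beta,\zeta'\rangle=-2\langle\beta,\alpha'\rangle\qquad\text{for all }\xi'.$$

As $U$ is open in a $B$-orbit, $T_xU=\mathfrak b/(\mathfrak b\cap\mathfrak b_x)$, and $\alpha'$ represents $\xi'$ in this quotient. So the vectors $\alpha'$ and the subspace $\mathfrak b\cap\mathfrak b_x$ together span $\mathfrak b$. Therefore $\beta\in\mathfrak b^\perp=\mathfrak n$.

Now $\zeta=\alpha-\beta\in\mathfrak n\cap\mathfrak n^-=0$. The map $x\mapsto v$ is an immersion, so $\xi=0$. ∎

**Proposition 7.** $\mathcal L^d(U)\ne0$.

*Proof.* Fix $x\in U$, and let $2m$ be the rank of $\eta_x$. By Lemma 6, the forms $d\log t_{ii}$ span the dual of $\ker\eta_x$. Choose diagonal entries $a_1,\dots,a_{d-2m}$ of $t$ whose logarithmic derivatives restrict to a basis of this dual. Then
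$$\eta^m\wedge d\log a_1\wedge\cdots\wedge d\log a_{d-2m}$$
is nonzero at $x$. It lies in $\mathcal L^d(U)$ by Lemmas 4 and 5. ∎

**Part 1 of Theorem A in characteristic zero.** Let $X=\overline{BwP/P}$, where $P\supseteq B$ and $w$ is the shortest element of its coset. Then $\dim X=\ell(w)=d$. Let $\pi:Z\to G/B$ be the Bott–Samelson variety of a reduced word for $w$. We use the following facts [BK, §§2.2, 3.3].

- $Z$ is smooth and projective of dimension $d$.
- There is a reduced divisor $\partial Z$ such that $\pi$ maps $Z\setminus\partial Z$ isomorphically onto $BwB/B$.
- $-K_Z\sim\partial Z+\pi^*D^-$, where $D^-$ is the sum of the opposite Schubert divisors. The complement of $D^-$ is $B^-B/B$.
- The derived pushforward of $\mathcal O_Z$ to $X$ is $\mathcal O_X$.

Thus $D=\partial Z+\pi^*D^-$ is an effective anticanonical divisor with complement $U$. Proposition 7 and Theorem C give $\operatorname{Rdim}Z=\operatorname{Ddim}Z=d$. Lemma 1 and (1) give the assertions for $X$.

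**Part 1 in characteristic $p$.** Schubert varieties in $G/P$ are globally F-regular in every positive characteristic, by Lauritzen, Raben-Pedersen and Thomsen [LRT]. Apply Theorem B.

**Part 2.** The split variety $G/P$ is defined over the prime field, which is perfect. By part 1 and Lemma 2, its diagonal dimension over the prime field equals its dimension. Apply Lemma 2 twice more: first extend to a finite separable splitting field of $X$, then descend to the ground field. This gives $\operatorname{Ddim}X\le\dim X$, and (1) gives equality throughout. ∎

## 6. Proof of Theorem D

**Part 1.** Let $Y=\{h(x_0,\dots,x_{n+1})=0\}$. Regard its ambient space as the hyperplane $\{y=0\}$ in $\mathbb P^{n+2}$, and let $\pi:X\to\mathbb P^{n+2}$ be the blow-up along $Y$.

By Orlov's blow-up formula, $D^b(Y)$ is a semiorthogonal component of $D^b(X)$. Diagonal dimension does not increase on passing to such a component [EL], so
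$$\operatorname{Ddim}Y\le\operatorname{Ddim}X. \tag{9}$$
By Theorem B it suffices to show that $X$ is globally F-regular.

We use the criterion of [SS, Thm. 3.9]. A normal variety $X$ is globally F-regular if it has an effective divisor $D$ such that $X\setminus D$ is globally F-regular and $\mathcal O_X\to F_*\mathcal O_X(D)$ splits. Smooth affine varieties are globally F-regular.

Let $D$ be the strict transform of $\{y=0\}$ plus $\sum_i\pi^*\{x_i=0\}$. Its complement is the blow-up chart $\{yz=h\}\subset\mathbb G_m^{n+1}\times\mathbb A^2_{y,z}$, which is smooth and affine.

The centre $Y$ has codimension two. So the invariant volume form $\Omega$ of the torus of $\mathbb P^{n+2}$ has divisor $-D$ on $X$. The Cartier operator fixes $\Omega$. Hence the trace map
$$F_*\mathcal O_X((p-1)D)=F_*\omega_X^{1-p}\to\mathcal O_X$$
sends $1$ to $1$. Its restriction to $F_*\mathcal O_X(D)$ is the required splitting.

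**Part 2.** Let $Y$ be the quintic. Choose a derivation $\partial$ of $\mathbb C$ with $\partial\psi=1$. Let $Y'$ be the base change of $Y$ along the ring map
$$\mathbb C\to\mathbb C[\epsilon]/(\epsilon^2),\qquad a\mapsto a+\epsilon\,\partial a.$$
Then $Y'$ is the quintic with parameter $\psi+\epsilon$. The projection $Y'\to Y$ is a morphism of schemes, not over $\mathbb C$, that restricts to the identity on $Y$.

Let $\kappa\in H^1(Y,T_Y)$ be the Kodaira–Spencer class of $Y'$. By Griffiths' description of the Yukawa coupling [Vo, Ch. 6], the class $\kappa^3\in H^3(Y,\Lambda^3T_Y)$ is nonzero exactly when $(x_0\cdots x_4)^3$ is nonzero in the Jacobian ring. This holds at $\psi=0$, where the Jacobian ideal is $(x_0^4,\dots,x_4^4)$. The condition is open and defined over $\mathbb Q$, so it holds for transcendental $\psi$.

Consider the first-order deformation $\mathcal V=Y\times_{\mathbb C}Y'$ of $Y\times Y$. For $K\in D^b(Y\times Y)$, let $o_K:K\to K[2]$ be the product of the Atiyah class of $K$ with the Kodaira–Spencer class $(0,\kappa)$ of $\mathcal V$. It is natural in $K$. By [HT], it vanishes if $K$ extends to a perfect complex on $\mathcal V$.

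Both projections $Y\times Y\to Y$ extend to morphisms of schemes $\mathcal V\to Y$. So every rank-one kernel extends to $\mathcal V$, and so does every morphism of the form $a\boxtimes a'$. By the Künneth formula, every morphism between shifted rank-one kernels is a finite sum of such morphisms. Thus cones of morphisms between finite sums of shifted rank-one kernels also extend. It follows that $o$ vanishes on $\mathcal R_1$.

If $K'\to K\to K''$ is a triangle with $o_{K'}^i=0$ and $o_{K''}^j=0$, then naturality gives $o_K^{i+j}=0$. Grouping six layers into three pairs, we conclude that $o^3$ vanishes on $\mathcal R_5$.

On the other hand, the local-to-global spectral sequence
$$H^i(Y,\Lambda^jT_Y)\Longrightarrow\operatorname{Ext}^{i+j}(\mathcal O_\Delta,\mathcal O_\Delta)$$
is multiplicative, and it degenerates in characteristic zero [Sw]. The local component of the Atiyah class of $\mathcal O_\Delta$ is, up to sign, the projection $T_{Y\times Y}|_\Delta\to N_\Delta=T_Y$. So $o_{\mathcal O_\Delta}$ has leading term $\pm\kappa$, and its cube has leading term $\pm\kappa^3\neq0$. Therefore $\mathcal O_\Delta\notin\mathcal R_5$, and (1) gives $\operatorname{Ddim}Y=6$.

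**Part 3.** These quintics form a smooth projective family over $\operatorname{Spec}\mathbb Z\big[\psi,\tfrac1{5(\psi^5-1)}\big]$. By part 1 and Lemma 2, every closed fibre has diagonal dimension at most $5$. By part 2 and Lemma 2, the generic fibre has diagonal dimension $6$. So upper semicontinuity fails.

Finally, let $X$ be the blow-up of $\mathbb P^5_{\mathbb C}$ along the quintic $Y\subset\mathbb P^4$ of part 2. Let $L$ be the hyperplane class and $E$ the exceptional divisor. The linear systems $|L|$ and $|5L-E|$ are base-point free and together embed $X$. So $-K_X=6L-E$ is ample. The inequality (9) holds over $\mathbb C$ as well, and gives $\operatorname{Ddim}X\ge6$. ∎
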